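\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\A{\mathcal A}
\def\Lv{\mathcal L}
\def\O{\mathcal O}
\def\dbar{\overline\partial}
\def\Omegabar{\overline\Omega}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\dist{\operatorname{dist}}
\def\sing{\operatorname{sing}}
\def\proof{\noindent{\bf Proof. }}
\def\epf{\hfill$\Box$\medskip}

\begin{document}
\title{Analytic Pseudolocal Solution Operators\\ for $\dbar$ and $\dbar_b$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Throughout, $n\ge2$, and ``analytic'' means real analytic. Let $\Omega\subset\CC^n$ be a bounded pseudoconvex domain with analytic boundary. We write $N$ for its Neumann operator, $G=\dbar^*N$ for the canonical solution operator, and $P$ for the Bergman projection onto the nullspace of $\dbar$. Analyticity at a point of $\partial\Omega$ means analyticity up to the boundary. We work with $(0,q)$ forms; in $\CC^n$ the results pass coefficientwise to $(p,q)$ forms.

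Let $M$ be a compact analytic CR manifold of hypersurface type and dimension $2n-1$, with an analytic Hermitian metric. We assume that $M$ is pseudoconvex: the complex tangent spaces are annihilated by a nowhere zero real $1$-form $\theta$ whose Levi form is nonnegative. Locally $M$ is a hypersurface in $\CC^n$, but no global embedding is assumed. When $\dbar_b$ has closed range in $L^2$, we write $N_b$ for the partial inverse of $\Box_b$, $G_b=\dbar_b^*N_b$ for the canonical solution operator, and $S$ for the Szeg\H o projection.

Denote by $WF$ and $WF_A$ the smooth and analytic wave front sets, by $\Delta$ the diagonal of $M\times M$, and by $N^*\Delta=\{(x,\xi;x,-\xi)\}$ its conormal bundle. Let $\A$ be the class of operators on $M$ whose kernels $k$ satisfy $WF_A(k)\subset N^*\Delta$. These operators act on $C^\infty$ and on distributions. They do not enlarge analytic, Gevrey or smooth wave front sets [H2, \S\S8.2, 8.5].

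In the strictly pseudoconvex case, the analytic regularity theory of the canonical solutions goes back to Tartakoff [Ta] and Treves [Tv]. For weakly pseudoconvex boundaries, analytic regularity fails both locally [CG] and globally [Ch]. In answer to a question of Sibony, Christ and Li [CL] showed that better solutions exist. Every $\dbar$-closed form analytic on all of $\Omegabar$ has a primitive analytic on $\Omegabar$, and every $\dbar_b$-exact $(0,1)$ form analytic on all of $\partial\Omega$ has an analytic primitive. They solve the equation on a neighborhood that depends on the datum. This gives no linear operator, no estimate, and no information about data that are analytic only in part of the boundary. For convex domains, analytic regularity of explicit integral operators was studied by S.-C.~Chen [Cn1] and Z.~Chen [Cn2]; the latter treats $(0,1)$ forms, under a further convexity condition at the point in question.

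We show that one linear operator, an arbitrarily small smoothing perturbation of the canonical one, solves the equation without creating any analytic singularity. We also determine the pseudoconvex CR manifolds on which this is possible.

\begin{theorem}
Let $M$ be a compact pseudoconvex analytic CR manifold of hypersurface type and dimension $2n-1\ge3$. The following are equivalent.

(i) $M$ contains no germ of a complex curve and, if $n=2$, $\dbar_b$ has closed range in $L^2$.

(ii) For every scalar distribution $u$ there is a distribution $v$ with $\dbar_bv=\dbar_bu$ that is analytic wherever $\dbar_bu$ is.

(iii) For each $1\le q\le n-1$ there is $T_b\in\A$, from $(0,q)$ forms to $(0,q-1)$ forms, such that $\dbar_bT_b\dbar_b=\dbar_b$.

When these conditions hold, $T_b$ can be chosen so that the kernel of $T_b-G_b$ is smooth and lies in any prescribed neighborhood of $0$ in $C^\infty(M\times M)$.
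\end{theorem}

Condition (i) holds for $M=\partial\Omega$, by [DF] and [K3]. For every exact form $f$, the solution $u=T_bf$ of $\dbar_bu=f$ satisfies
$$WF_A(u)=WF_A(f),$$
and no solution can have a smaller analytic wave front set.

\begin{theorem}
Let $\Omega\subset\CC^n$ be a bounded pseudoconvex domain with analytic boundary, and let $1\le q\le n$. There is a bounded linear operator $T:L^2_{(0,q)}(\Omega)\to L^2_{(0,q-1)}(\Omega)$ with the following properties.

(i) If $\dbar f=0$, then $\dbar Tf=f$, and $Tf$ is analytic at every point of $\Omegabar$ at which $f$ is analytic.

(ii) The kernel of $T-G$ belongs to $C^\infty(\Omegabar\times\Omegabar)$, and can be placed in any prescribed neighborhood of $0$ in that space.
\end{theorem}

These statements contain the two theorems of [CL]. Moreover, $T$ and $T_b$ inherit every Sobolev, $L^p$ and H\"older estimate that holds for the canonical solutions, with the same gain. By [Ch], the smooth kernel in Theorem 1.1 cannot in general be taken analytic.

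Our methods also correct the two projections.

\begin{corollary}
(i) If $M$ satisfies the conditions of Theorem 1.1, there is a bounded projection $\tilde S\in\A$ of $L^2(M)$ onto the CR functions such that $\tilde S-S$ has an arbitrarily small smooth kernel.

(ii) For $\Omega$ and $q$ as in Theorem 1.2, there is a bounded projection $\tilde P$ of $L^2_{(0,q-1)}(\Omega)$ onto the nullspace of $\dbar$ such that $\tilde Pu$ is analytic at every point of $\Omegabar$ at which $u$ is. The kernel of $\tilde P-P$ is arbitrarily small in $C^\infty(\Omegabar\times\Omegabar)$.
\end{corollary}

The main step is to construct a Leray map that extends holomorphically, in both variables, to wedges whose openings approach a half-space. Combining bumping with Skoda's division theorem is an idea of Range [R] in $\CC^2$; see also Shi [Sh]. Here the division is carried out once, in $\CC^{3n}$, with the complexified boundary point among the variables.

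\section{A division problem}

In this section and the next we work near a point of $M$, and assume that $M$ contains no germ of a complex curve. Choose coordinates in which the point is $0$ and $M=\{r=0\}$, where
$$r=\Re z_n+F(z_1,\dots,z_{n-1},\Im z_n),\qquad F(0)=0,\quad dF(0)=0,$$
and $\{r<0\}$ is the pseudoconvex side. Let $\tilde r(z,w)$ be the holomorphic function with $\tilde r(z,\bar z)=r(z)$. For a complex vector $X$ write $Xf=\sum X_j\,\partial f/\partial z_j$, and let $\Lv f$ be the complex Hessian of $f$ evaluated on $X$.

The point $0$ is of finite type [DA, Chapter 4]. We may therefore use the following local theorem of Catlin [Ca, Theorem 9.2].

\begin{lemma}
There are $0<\epsilon<1$, $c>0$ and a neighborhood of $0$ in which, for every small $\delta>0$, the strip $\{-\delta<r<0\}$ carries a smooth function $\lambda_\delta$ with $|\lambda_\delta|\le1$ and $\Lv\lambda_\delta\ge c\delta^{-2\epsilon}|X|^2$.
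\end{lemma}

Such weights are the standard tool for bumping a finite type boundary. We need a bumping in two variables. For $(z,w)\in\CC^{2n}$ put
$$r_1=r(z),\qquad r_2=r(\bar w),\qquad d=|z-\bar w|.$$

\begin{lemma}
There are $\alpha>0$, $\beta>2$ and a continuous plurisubharmonic function $\Phi(z,w)$ near $0$ such that
\begin{equation}\label{Phi}
-Cd^\beta\le\Phi-r_1-r_2\le C(|r_1|+|r_2|)(|r_1|+|r_2|+d)^\alpha-d^\beta .
\end{equation}
\end{lemma}

\proof Translation in $\Re z_n$ adds a constant to $r$. Translate $\lambda_{8\delta}$ by $4\delta$, and then replace it by $e^{\lambda_{8\delta}-1}$. After renaming, we have functions $\lambda_\delta$ on $\{|r|<4\delta\}$ with $0<\lambda_\delta\le1$ and $\Lv\lambda_\delta\ge|X\lambda_\delta|^2+c\delta^{-2\epsilon}|X|^2$. Thus $\mu_\delta=\lambda_\delta(z)+\lambda_\delta(\bar w)$ satisfies
\begin{equation}\label{mu}
0<\mu_\delta\le2,\qquad \Lv\mu_\delta\ge\tfrac12|X\mu_\delta|^2+c\delta^{-2\epsilon}|X|^2,
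\end{equation}
where now $X\in\CC^{2n}$.

Fix $\alpha=\epsilon/2$ and an even integer $m>1/\epsilon$. Set $\beta=m(1+\alpha)$, $r_3=d^m$, and
$$\tau^2=\sum_{j=1}^3r_j^2,\qquad \nu^2=\sum_{j=1}^3|Xr_j|^2,\qquad \ell=|\Lv r_1|+|\Lv r_2|,$$
$$e=\tau^\alpha\ell+\tau^{1+\alpha-2/m}|X|^2 .$$
All level sets of $r$ are pseudoconvex, so $\Lv r_j\ge-C|X|\nu$ for $j=1,2$. Hence
\begin{equation}\label{L1}
\Lv(r_1+r_2)\ge\ell-C|X|\nu .
\end{equation}
Also $|\Lv r_3|\le C\tau^{1-2/m}|X|^2$ and $|\Lv d^\beta|\le Ce$. The real Hessian of $|y|^{1+\alpha}$ on $\RR^3\setminus0$ is at least $\alpha|y|^{\alpha-1}$. So where $\tau>0$, the chain rule gives
\begin{equation}\label{L2}
\Lv\tau^{1+\alpha}\ge\alpha\tau^{\alpha-1}\nu^2-Ce .
\end{equation}

Take $\chi\in C_0^\infty((\frac12,4))$ with $0\le\chi\le1$ and $\chi=1$ on $[1,2]$. Put $\chi_\delta=\chi(\tau/\delta)$ and
$$h=\sum_\delta\delta^{1+\alpha}\chi_\delta^2\mu_\delta,$$
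summed over all small $\delta=2^{-k}$. At each point at most three terms are nonzero, and these have $\delta\sim\tau$. Hence $0\le h\le C_0\tau^{1+\alpha}$. By (\ref{mu}) and the Cauchy--Schwarz inequality,
$$\Lv(\chi_\delta^2\mu_\delta)\ge c\chi_\delta^2\delta^{-2\epsilon}|X|^2-8|X\chi_\delta|^2-2|\Lv\chi_\delta^2| .$$
Summing, we find for small $\tau>0$ that
\begin{equation}\label{L3}
\Lv h\ge c\tau^{1+\alpha-2\epsilon}|X|^2-C\tau^{\alpha-1}\nu^2-Ce .
\end{equation}

Define
$$\Phi=r_1+r_2+h+K\tau^{1+\alpha}-(K+C_0+1)d^\beta .$$
For a large fixed $K$, (\ref{L1})--(\ref{L3}) yield
$$\Lv\Phi\ge\ell-C|X|\nu+\tau^{\alpha-1}\nu^2+c\tau^{1+\alpha-2\epsilon}|X|^2-Ce .$$
Since $m>1/\epsilon$, for small $\tau$ the last term is absorbed by $\ell$ and half of the fourth term. The other half, together with the third term, is at least $c'\tau^{\alpha-\epsilon}|X|\nu$. This absorbs $C|X|\nu$, because $\alpha<\epsilon$. So $\Phi$ is plurisubharmonic where $\tau>0$. The set $\{\tau=0\}$ lies in the complex hypersurface $\{\tilde r=0\}$, and is therefore removable for the continuous function $\Phi$.

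Finally, (\ref{Phi}) follows from $0\le h\le C_0\tau^{1+\alpha}$ and $\tau^{1+\alpha}-d^\beta\le2\tau^\alpha(|r_1|+|r_2|)$. \epf

We use the division theorem of H\"ormander [H1] and Skoda [Sk] in the following form.

\begin{lemma}
Let $W$ be a bounded pseudoconvex open set in a complex Euclidean space. Let $f_1,\dots,f_n$ be polynomials with $\sum|f_j|\ge c\dist(\cdot,\partial W)$ on $W$. Then there are holomorphic $g_j$ on $W$ with $\sum f_jg_j=1$ and $|g_j|\le C\dist(\cdot,\partial W)^{-k}$ for some $k$.
\end{lemma}

Write $\langle a,b\rangle=\sum a_jb_j$ and $r'=(\partial r/\partial z_j)_j$. For $(z,\zeta)\in M\times M$ near $(0,0)$ we use analytic coordinates $(x,u)$. Here $x$ is a system of coordinates for $z$,
$$u_1=-\Im\langle r'(z),\zeta-z\rangle,$$
and $u_2,\dots,u_{2n-1}$ are the real and imaginary parts of $\zeta_j-z_j$ for $j<n$. Then $\Delta=\{u=0\}$ and
\begin{equation}\label{u1}
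\langle r'(z),\zeta-z\rangle=-iu_1+O(|u|^2).
\end{equation}

Let $\O^\pm$ consist of the functions, analytic for real $(x,u)$ near $0$ with $u\ne0$, that have the following property. For each $\kappa>0$ and each real point $(x_0,0)$, the function extends holomorphically to the wedge
$$\pm\Im u_1>\kappa|\Im(x,u)|$$
in some complex neighborhood of $(x_0,0)$, and is $O(|\Im u_1|^{-k})$ there for some $k$.

Each class $\O^\pm$ is an algebra, closed under differentiation. We identify its elements with their distributional boundary values as $\Im u_1\to\pm0$. This identification commutes with differentiation and with multiplication by analytic functions. Since $\kappa$ is arbitrary, [H2, Theorem 8.4.8] shows that the analytic wave front set of a boundary value contains only multiples of $du_1$ over $\Delta$. In particular,
\begin{equation}\label{WFO}
WF_A(f)\subset N^*\Delta\qquad\text{for }f\in\O^\pm .
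\end{equation}

\begin{proposition}
There are $g^\pm\in(\O^\pm)^n$ with $\langle g^\pm,\zeta-z\rangle=1$, such that $g^+$ is CR in $z$ and $g^-$ is CR in $\zeta$.
\end{proposition}

\proof By Taylor's formula,
\begin{equation}\label{tay}
|r(\zeta)+r(\bar w)-2\Re\tilde r(\zeta,w)|\le C|\zeta-\bar w|^2 .
\end{equation}
On a small ball $B$ about $0\in\CC^{3n}$ consider the plurisubharmonic function
$$\Psi(z,\zeta,w)=\Phi(z,w)-2\Re\tilde r(\zeta,w)+C_1|\zeta-\bar w|^2 .$$
If $C_1$ is large, (\ref{Phi}) and (\ref{tay}) give $\Psi\ge0$ on $\{z=\zeta\}$. So the pseudoconvex open set $W=B\cap\{\Psi<0\}$ misses $\{z=\zeta\}$. Lemma 2.3 supplies a holomorphic $g$ on $W$ with
$$\langle g,\zeta-z\rangle=1,\qquad |g|\le C\dist(\cdot,\partial W)^{-k}.$$
Let $\psi$ be obtained from $\Psi$ by replacing $\Phi$ with its upper bound from (\ref{Phi}). Then $\psi\ge\Psi$, and $\psi$ is Lipschitz. Hence a point near $0$ with $\psi<0$ lies in $W$, at distance at least $c|\psi|$ from $\partial W$.

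On $M\times M$ put $g^+=g(z,\zeta,\bar\zeta)$. Off the diagonal, $\psi(z,\zeta,\bar\zeta)=-|z-\zeta|^\beta<0$. So $g^+$ is analytic there, and CR in $z$.

Now extend the functions $z$, $\zeta$ and $w=\bar\zeta$ holomorphically to complex $(x,u)$, and let $v=\Im(x,u)$. Then $\tilde r(\zeta,w)=0$, while $r(z)$, $r(\zeta)$ and $|\zeta-\bar w|$ are $O(|v|)$. By (\ref{tay}), $r(\bar w)=-r(\zeta)+O(|v|^2)$. The function $r(\zeta)-r(z)$ vanishes for $v=0$, and by (\ref{u1}) its differential at a real point $(x_0,0)$ is $2\,d\Im u_1$. Therefore, as $(x,u)\to(x_0,0)$,
$$\psi\le r(z)-r(\zeta)+o(|v|)=-2\Im u_1+o(|v|).$$
In each wedge we thus have $\psi\le-\Im u_1$ near $(x_0,0)$. This proves $g^+\in(\O^+)^n$.

Put $g^-(z,\zeta)=-g^+(\zeta,z)$. The same calculation, with the two points exchanged, gives $g^-\in(\O^-)^n$. \epf

\section{Local fundamental solutions}

\begin{proposition}
Let $1\le q\le n-1$. On some neighborhood $U$ of $0$ in $M$ there is an operator $E$ whose kernel has analytic wave front set in $N^*\Delta$, such that $\dbar_bE\dbar_bh=\dbar_bh$ for all $(0,q-1)$ forms $h\in C_0^\infty(U)$.
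\end{proposition}

The kernel is of the Cauchy--Fantappi\`e type that Henkin [He] used for strictly pseudoconvex boundaries. We have no integrable bound for $g^\pm$, so we join $g^+$ to $g^-$ through two explicit maps $b^\pm$. In this way functions from opposite wedges are never multiplied.

\medskip
\proof We compute with forms on $U\times U$ modulo the ideal generated by all $dz_j$ and $d\zeta_j$. Then $d$ induces $\dbar_b$ in the two variables. A form $k$ with distribution coefficients defines an operator
$$[k]f(z)=\int_{\zeta\in U}k\wedge f(\zeta)\wedge d\zeta_1\wedge\dots\wedge d\zeta_n ,$$
and by Stokes' theorem
\begin{equation}\label{stokes}
\dbar_b[k]f=[dk]f\pm[k]\dbar_bf .
\end{equation}
For $\sigma=(\sigma_1,\dots,\sigma_n)$ let $\omega(\sigma)=\sum_j(-1)^{j-1}\sigma_j\bigwedge_{l\ne j}d\sigma_l$. If $\langle\sigma,\zeta-z\rangle=1$, then $\sum(\zeta_j-z_j)d\sigma_j=0$, and so $d\omega(\sigma)=0$.

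\medskip\noindent{\it Step 1: joining $g^\pm$ to explicit maps.} Fix a large constant $\gamma$. For $t>0$ and $\gamma|s|\le t$ put
$$\sigma_{s,t}=s\,r'(z)+t(\bar\zeta-\bar z).$$
By (\ref{u1}),
$$\langle\sigma_{s,t},\zeta-z\rangle=-isu_1+tQ,\qquad Q=\sum Q_{jl}(x,u,s/t)\,u_ju_l .$$
The matrix $(Q_{jl})$ is holomorphic in $(x,u)$ near $0$, and its real part is uniformly positive definite. Let $b^\pm=\sigma_{\pm1,\gamma}$ and $p^\pm=\langle b^\pm,\zeta-z\rangle$. For complex $(x,u)$ near $0$,
\begin{equation}\label{Rep}
\Re p^\pm\ge\pm\Im u_1+c|\Re u|^2-C|\Im u|^2 .
\end{equation}
Hence $1/p^\pm\in\O^\pm$.

The form $\omega\big((1-\lambda)b^\pm/p^\pm+\lambda g^\pm\big)$ is closed in $(\lambda,z,\zeta)$. Integrating its $d\lambda$ coefficient over $[0,1]$ gives a form $k^\pm$, with coefficients in $\O^\pm$, such that
\begin{equation}\label{kpm}
dk^\pm=\omega(g^\pm)-\omega(b^\pm/p^\pm).
\end{equation}
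This identity, like $d\omega(g^\pm)=0$, holds in the wedges and therefore for the boundary values. By (\ref{WFO}), $WF_A(k^\pm)\subset N^*\Delta$.

\medskip\noindent{\it Step 2: joining $b^+$ to $b^-$.} With $\sigma=\sigma_{s,t}$, the form
$$\Theta=e^{-\langle\sigma,\zeta-z\rangle}\,d\sigma_1\wedge\dots\wedge d\sigma_n$$
is closed in $(s,t,z,\zeta)$. Let $k_R$ be its integral over the triangle $\gamma|s|\le t\le R$.

For a test function $\varphi(u)$ and $t\ge1$, substitute $u=t^{-1/2}y$. The function $e^{-tQ}\varphi$ stays bounded in the Schwartz class as a function of $y$. Hence for every $m$,
\begin{equation}\label{osc}
\Big|\int e^{isu_1-tQ}\varphi\,du\Big|\le C_m\,t^{-n+1/2}\,(1+|s|t^{-1/2})^{-m},
\end{equation}
uniformly for complex $x$ near $0$. If $\varphi(0)=0$, there is an extra factor $t^{-1/2}$.

The coefficient of $ds\wedge dt$ in $d\sigma_1\wedge\dots\wedge d\sigma_n$ is a polynomial of degree $n-2$ in $(s,t)$, with analytic coefficients that vanish for $u=0$. After pairing with $\varphi$, the integrand of $k_R$ is therefore $O\big(t^{-2}(1+|s|t^{-1/2})^{-2}\big)$, which is integrable over $t\ge1$. So $k_R$ converges to a limit $k^0$ that is holomorphic in $x$, with values in distributions in $u$. Consequently every covector in $WF_A(k^0)$ has zero $dx$ component. Near points with $u\ne0$ the integral converges exponentially, also for complex arguments, so $k^0$ is analytic there. Thus $WF_A(k^0)\subset N^*\Delta$.

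By Stokes' theorem, $dk_R$ is a signed sum of the integrals of $\Theta$ over the three sides of the triangle. The two slanted sides give
$$\omega(b^\pm)\int_0^{R/\gamma}e^{-\lambda p^\pm}\lambda^{n-1}\,d\lambda .$$
Replace $u_1$ by $u_1\pm i\eta$, with $\eta\ge0$ small. We have $\Re p^\pm\ge0$ by (\ref{Rep}), and $\partial p^\pm/\partial u_1\ne0$. Integration by parts shows that $\int e^{-\lambda p^\pm}\varphi\,du$ decreases rapidly in $\lambda$, uniformly in $\eta$. We may therefore interchange the limits $R\to\infty$ and $\eta\to0$. It follows that these two sides converge to the boundary values $(n-1)!\,\omega(b^\pm/p^\pm)$.

\medskip\noindent{\it Step 3: the third side.} Let $J_R$ be the integral of $\Theta$ over the side $t=R$. We claim that for each $(0,q)$ form $f\in C_0^\infty(U)$,
\begin{equation}\label{delta}
[J_R]f\to\pm(2\pi i)^nf
\end{equation}
pointwise and boundedly, with a fixed sign.

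Fix $z$, and make a unitary change of coordinates so that $r'(z)=(0,\dots,0,a)$ with $a>0$. The definition of $[J_R]$ is invariant under this change. Use $\zeta'-z'$ and $y=\Im(\zeta_n-z_n)$ as coordinates on $M$, where $\zeta'=(\zeta_1,\dots,\zeta_{n-1})$. Substitute $s=R^{1/2}\tilde s$, and dilate $(\zeta'-z',y)$ by $R^{1/2}$. By (\ref{osc}), the integral in $\zeta$ is dominated by $C(1+|\tilde s|)^{-2}$.

In the limit the coefficients are frozen at $\zeta=z$, and terms containing a factor $s/R$ disappear. The surviving differential form is
$$\pm a\bigwedge_{l<n}(d\bar\zeta_l-d\bar z_l)\wedge f\wedge d\zeta_1\wedge\dots\wedge d\zeta_n .$$
In this product each $d\bar\zeta_l$, $l<n$, occurring in $f$ may be replaced by $d\bar z_l$. The component of top degree in $\zeta$ is then $\pm a\,i(2i)^{n-1}f(z)\wedge dV(\zeta')\,dy$. Since
$$\int_\RR\Big(\iint a\,e^{-ia\tilde sy-|\zeta'|^2-y^2}\,dV(\zeta')\,dy\Big)d\tilde s=2\pi^n,$$
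we obtain (\ref{delta}).

\medskip\noindent{\it Step 4: conclusion.} By (\ref{kpm}) and (\ref{delta}), a linear combination $k$ of $k^0$, $k^+$ and $k^-$ satisfies, on $(0,q)$ forms,
$$[dk]=I+c_+[\omega(g^+)]+c_-[\omega(g^-)]$$
for some constants $c_\pm$. Because $g^+$ is CR in $z$, the form $\omega(g^+)$ has degree $n-1$ in $\zeta$. So $[\omega(g^+)]$ annihilates forms of positive degree. Likewise $\omega(g^-)$ has degree $0$ in $\zeta$, so $[\omega(g^-)]h=0$, since $h$ has degree at most $n-2$. As $\omega(g^-)$ is closed, (\ref{stokes}) gives $[\omega(g^-)]\dbar_bh=0$. Applying (\ref{stokes}) to $k$ and $f=\dbar_bh$ now proves the proposition, with $E=[k]$. \epf

\section{Two lemmas on wave front sets}

The first lemma is a variant of the decomposition theorem of Bengel and Schapira [BS]. We include a proof by the FBI transform.

\begin{lemma}
Let $k$ be a distribution section of an analytic vector bundle over a compact analytic manifold $X$.

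(i) If $O$ is a neighborhood of $x_0\in X$, there is $k'$ such that $k-k'$ is analytic near $x_0$ and $WF_A(k')$ lies in the part of $WF_A(k)$ over $O$.

(ii) There is $k'$ such that $WF_A(k')\subset WF(k)$, and $k-k'$ is smooth and lies in any prescribed neighborhood of $0$ in $C^\infty$.
\end{lemma}

\proof First let $k$ be a compactly supported distribution on $\RR^m$. Put
$$e_{y,\xi}(x)=e^{i\langle x-y,\xi\rangle-|\xi||x-y|^2},\qquad \mathcal Fk(y,\xi)=(k,e_{y,\xi}).$$
A covector lies outside $WF(k)$ if and only if $\mathcal Fk$ decreases rapidly in a conic neighborhood of it. It lies outside $WF_A(k)$ if and only if the decrease is exponential [De]. We use Lebeau's identity (see [De]),
$$\delta(x-x')=(2\pi)^{-m}\int e^{i\langle x-x',\xi\rangle-|\xi||x-x'|^2/2}\Big(1+\frac{i\langle x-x',\xi\rangle}{2|\xi|}\Big)d\xi .$$
The exponential here equals $(2|\xi|/\pi)^{m/2}\int e_{y,\xi}(x)\overline{e_{y,\xi}(x')}\,dy$. Hence, in the sense of distributions,
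\begin{equation}\label{fbi}
k(x)=\iint\Big(a_0(y,\xi)+\sum x_ja_j(y,\xi)\Big)e_{y,\xi}(x)\,|\xi|^{m/2}\,dy\,d\xi .
\end{equation}
The $a_j$ are combinations, with bounded coefficients, of $\mathcal Fk$ and the $\mathcal F(x_lk)$.

For a measurable set $B$, let $k_B$ be the part of (\ref{fbi}) with $(y,\xi)\in B$. If the functions $1_Ba_j$ decrease exponentially in a conic neighborhood of $(y_0,\xi_0)$, then $(y_0,\xi_0)\notin WF_A(k_B)$. Indeed, that neighborhood and the region $|y-y_0|>c$ contribute functions analytic near $y_0$. The remainder splits into finitely many integrals in which $\xi$ ranges over a narrow closed convex cone not containing $\xi_0$. Since $|e_{y,\xi}(x+iv)|\le e^{-\langle v,\xi\rangle+|\xi||v|^2}$, each of these is a boundary value from the dual cone, and [H2, Theorem 8.4.8] applies.

Let $Y\subset\RR^m$ be compact. For $B=Y\times\RR^m$, the set $WF_A(k_B)$ lies in the part of $WF_A(k)$ over $Y$, and $k-k_B$ is analytic in the interior of $Y$. This gives (i).

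For (ii), let $\Gamma_l$ be the set of $(y,\xi)$ for which $(y,\xi/|\xi|)$ is within distance $1/l$ of $WF(k)$. Choose $R_l\uparrow\infty$ so that $|a_j|\le|\xi|^{-l}$ when $y\in Y$, $|\xi|\ge R_l$ and $(y,\xi)\notin\Gamma_l$. Take
$$B=\bigcup_l\big(\Gamma_l\cap\{y\in Y,\ R_l\le|\xi|<R_{l+1}\}\big).$$
Then $WF_A(k_B)\subset WF(k)$, and $k-k_B$ is smooth in the interior of $Y$.

In general, embed $X$ analytically in $\RR^m$ and realize the bundle as an analytic summand of a trivial one. Let $\pi$ be an analytic tubular retraction, and let $\chi$ be a cutoff equal to $1$ near $X$. Apply the above to $\chi\pi^*k$. For $Y$ take a small neighborhood of $x_0$ in case (i), and of $X$ in case (ii). No covector $\pi^*\xi$ with $\xi\ne0$ is conormal to $X$. So $k_B$ restricts to $X$, with the required wave front set [H2, Theorem 8.5.1]. Finally, in (ii), we make $k-k'$ small by adding to $k'$ an analytic approximation of $k-k'$. \epf

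The second lemma is the usual subelliptic regularity argument, with a parameter.

\begin{lemma}
Let $L$ be a formally self-adjoint classical pseudodifferential operator of order $2$ on a Hermitian bundle over $M$, and let $V\subset T^*M\setminus0$ be an open cone. Suppose that for some $\epsilon>0$ and every $\Psi$ of order $0$ microsupported in $V$,
\begin{equation}\label{sub}
\|\Psi f\|_\epsilon^2\le C_\Psi\big((Lf,f)+\|f\|^2\big),\qquad f\in C^\infty .
\end{equation}
Let $X$ be $M$ or a point, let $k$ be a distribution on $M\times X$, and let $L$ act in the first variable. If $k$ and $Lk$ are microlocally $H^s$ in an open cone $\Gamma\subset V\times T^*X$, then $k$ is microlocally $H^{s+\epsilon}$ in $\Gamma$. In particular,
$$WF(k)\cap(V\times T^*X)\subset WF(Lk).$$
\end{lemma}

\proof On a closed subcone of $\Gamma$, the first covariable dominates the second. There, operators in the first variable are microlocally pseudodifferential on $M\times X$ [H2, Theorem 18.1.35]. Let $B$ range over a family of self-adjoint smoothing operators that is bounded in order $s$, has scalar principal symbols, and is microsupported in such a subcone. Integrating (\ref{sub}) over $X$ gives
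$$\|Bk\|_\epsilon^2\le C(LBk,Bk)+O(1).$$
Moreover,
$$(LBk,Bk)=\Re(BLk,Bk)-\tfrac12([B,[B,L]]k,k).$$
The double commutators are bounded in order $2s$, so the right side is bounded. Now let $B$ tend to an operator that is elliptic of order $s$ at a given point of $\Gamma$. \epf

\section{Proof of Theorem 1.1}

Fix $q$, and write $D$ for $\dbar_b$ acting on $(0,q-1)$ forms. For $A\in\A$, let $\sing A$ be the set of $x$ such that the kernel of $A$ is not analytic at $(x,x)$. The class $\A$ contains the analytic differential operators. By the rules for products and integrals in [H2, \S8.5], it is closed under composition, and
\begin{equation}\label{sing}
\sing(A_1A_2)\subset\sing A_1\cap\sing A_2 .
\end{equation}

\begin{lemma}
If $M$ contains no germ of a complex curve, there is $E\in\A$ such that $K=D-DED$ has an analytic kernel.
\end{lemma}

\proof Given $x\in M$, multiply the kernel from Proposition 3.1 by a cutoff equal to $1$ near $(x,x)$, and apply Lemma 4.1(i). This gives $E_x\in\A$ with $x\notin\sing(D-DE_xD)$. By compactness there are $E_1,\dots,E_m\in\A$ such that the closed sets $\sing(D-DE_jD)$ have no common point. Expanding the product, write
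$$(I-E_1D)\cdots(I-E_mD)=I-ED,\qquad E\in\A .$$
Since $D(I-E_lD)=(I-DE_l)D$, for every $j$ we have
$$D-DED=\prod_{l<j}(I-DE_l)\cdot(D-DE_jD)\cdot\prod_{l>j}(I-E_lD).$$
By (\ref{sing}), $\sing(D-DED)$ is empty. \epf

We next recall Kohn's microlocal subelliptic estimates ([K2], together with [DF]; see also [Kh]). The characteristic set of $\Box_b$ consists of two half-line bundles $\Sigma^+$ and $\Sigma^-$, spanned by $\pm\theta$ in a suitable order. Put
$$V_0=(T^*M\setminus0)\setminus\Sigma^+,\qquad V_{n-1}=(T^*M\setminus0)\setminus\Sigma^-,$$
and $V_j=T^*M\setminus0$ for $0<j<n-1$. If $M$ contains no germ of a complex curve, then $L=\Box_b$ on $(0,j)$ forms satisfies (\ref{sub}) with $V=V_j$. For $n\ge3$ this implies that $\dbar_b$ has closed range in every degree. Thus $N_b$ is bounded on $L^2$ whenever (i) holds.

\begin{lemma}
If (i) holds, the kernel of $G_b$ has its smooth wave front set in $N^*\Delta$.
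\end{lemma}

\proof On $(0,j)$ forms, $\Box_bN_j=I-H_j$ and $\Box_bH_j=0$, where $N_j=N_b$ and $H_j$ is the harmonic projection. Apply Lemma 4.2 first to the kernel of $H_j$, and then to that of $N_j$. It shows that $WF(N_j)\cap(V_j\times T^*M)\subset N^*\Delta$. Now $V_{q-1}\cup V_q=T^*M\setminus0$, and
$$G_b=D^*N_q=N_{q-1}D^*,\qquad G_b^*=N_qD=DN_{q-1}.$$
The first pair of formulas settles all points $(x,\xi;y,\eta)$ with $\xi\ne0$. The second pair settles those with $\eta\ne0$. \epf

\noindent{\bf Proof that (i) implies (iii), with the final assertion.} In this proof write $G=G_b$. By Lemma 5.2, $G$ acts on smooth forms and on distributions, and $DGD=D$. Take $E$ and $K$ from Lemma 5.1, so that $K=D(I-ED)=(I-DE)D$.

We first make $K$ small. Let $F$ be obtained by composing $G$ on both sides with orthogonal projections onto large finite dimensional spaces of analytic forms. Then $F$ has an analytic kernel. Since $K$ is compact, $\|K(G-F)K\|$ can be made as small as we wish. Define $E'\in\A$ by expanding
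$$I-E'D=(I-ED)(I-FD)(I-ED).$$
Then
$$D-DE'D=(I-DE)\,D(G-F)D\,(I-ED)=K(G-F)K .$$
After replacing $E$ by $E'$, we may therefore assume that $\|K\|\,\|G\|<1$ on $L^2$.

We next remove $K$ altogether. Since $DGK=K=KGD$,
$$DED=(I-KG)D=D(I-GK).$$
Put
$$Y=(I-KG)^{-1}K(I-GK)^{-1}=\sum_{j\ge0}(j+1)K(GK)^j .$$
This has the form $K+KY'K$ with $Y'$ bounded on $L^2$, so $Y$ has an analytic kernel. Also $Y=DGYGD$. Hence
$$DE\,Y\,ED=(DED)\,GYG\,(DED)=(I-KG)Y(I-GK)=K .$$
Thus $E_0=E+EYE$ belongs to $\A$ and satisfies $DE_0D=D$.

Finally, Lemmas 5.2 and 4.1(ii) give $G=A+B$, where $A\in\A$ and $B$ has an arbitrarily small smooth kernel. Define
$$T_b=A+E_0(D-DAD)E_0\in\A .$$
Because $D-DAD=DBD$, we have $DT_bD=DAD+DBD=D$, and
$$T_b-G=E_0DBDE_0-B .$$
The operator $E_0$ and its transpose are continuous on $C^\infty$, and do not depend on $B$. So the last kernel is smooth, and tends to $0$ with that of $B$. \epf

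That (iii) implies (ii) is immediate: take $v=T_b\dbar_bu$.

\medskip\noindent{\bf Proof that (ii) implies (i).} Here $q=1$. Suppose that $M$ contains a complex curve. Take two points $p\ne p'$ on a small nonsingular disc in it, inside one coordinate patch. Apply Lemma 2.3 to the functions $z_j-p_j$ on the pseudoconvex side of $M$, in a small ball about $p$. The resulting $g_j$ have CR distributions as boundary values near $p$, and $\sum(z_j-p_j)g_j=1$. So one of them, say $g$, is not analytic at $p$.

Let $u=\chi g$, where the cutoff $\chi$ is $1$ near $p$ and $0$ near $p'$. Then $Du$ vanishes near both points. With $v$ as in (ii), the CR distribution $u-v$ is analytic at $p'$ but not at $p$. An analytic CR function extends holomorphically. By the theorem of Hanges and Treves ([HT]; see also [Tr]), holomorphic extendibility of a CR distribution to a full neighborhood propagates along any connected complex curve in $M$. This is a contradiction.

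Now let $n=2$, and take $E$ and $K$ from Lemma 5.1. For $u\in L^2$ the form $Ku=D(u-EDu)$ is analytic. By (ii), it equals $Dv$ for some analytic $v$. The closed graph theorem then shows that $Ku=Dv$ has a solution with $\|v\|_1\le C\|u\|$.

Let $\mathcal E$ be the spectral subspace of $D^*D$ for $[0,1]$. If $u\in\mathcal E$, then $\Box_b^ju$ and $\Box_b^jDu$ belong to $L^2$ for all $j$. Repeated use of Lemma 4.2 gives $WF(u)\subset\Sigma^+$ and $WF(Du)\subset\Sigma^-$. Hence $Du$ is smooth, and $D:\mathcal E\to C^\infty$ is continuous by the closed graph theorem.

If the range of $D$ were not closed, there would be an orthonormal sequence $u_k\in\mathcal E$, orthogonal to the nullspace of $D$, with $\|Du_k\|\to0$. Being bounded in $C^\infty$, the forms $Du_k$ would tend to $0$ in $C^\infty$. Choose $v_k$ bounded in $H^1$ with $Dv_k=Ku_k$. Then $u_k-EDu_k-v_k$ lies in the nullspace of $D$, so
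$$1=(u_k,EDu_k)+(u_k,v_k).$$
Both terms tend to $0$, the second because $u_k\to0$ weakly and $\{v_k\}$ is precompact in $L^2$. This contradiction completes the proof of Theorem 1.1. \epf

\section{Proof of Theorem 1.2}

Let $M=\partial\Omega$. Call an operator between forms on $\Omegabar$ or $M$ \emph{pseudolocal} if its output is analytic at every point where its input is. Let $\vartheta$ be the formal adjoint of $\dbar$, so that $\Box=\dbar\vartheta+\vartheta\dbar$ is a constant multiple of the Laplacian.

Let $H$ denote harmonic extension, and let $\Gamma$ be the inverse of $\Box$ with Dirichlet conditions. Both are pseudolocal, by analytic boundary regularity for the Dirichlet problem [MN]. So is $H^*$, since $H^*f$ is a constant multiple of the normal derivative of $\Gamma f$.

By [K1] and [DF], $N$ preserves $C^\infty(\Omegabar)$, and for some $\epsilon>0$
\begin{equation}\label{neu}
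\|u\|_\epsilon^2\le C\,Q(u,u),\qquad Q(u,v)=(\dbar u,\dbar v)+(\vartheta u,\vartheta v),
\end{equation}
for all smooth $(0,q)$ forms $u$ in the domain of $\dbar^*$.

\begin{lemma}
There is a continuous pseudolocal operator $E$ from $C^\infty_{(0,q)}(\Omegabar)$ to $C^\infty_{(0,q-1)}(\Omegabar)$ such that $\dbar Ef=f$ whenever $\dbar f=0$.
\end{lemma}

\proof Let $\mathcal N$ be convolution with the fundamental solution of $\Box$. The map $g\mapsto\mathcal N(1_\Omega g)|_\Omega$ is continuous on $C^\infty(\Omegabar)$, by classical potential theory. It is also pseudolocal. Indeed, if $g$ is analytic near a boundary point, solve $\Box w=g$ there with zero Cauchy data on $M$. Then $w$ is analytic, and $\mathcal N(1_\Omega g)-1_\Omega w$ is harmonic across $M$.

Let $f_b$ be the tangential part of $f$ on $M$. Put $v=HT_bf_b$ if $q<n$, and $v=0$ if $q=n$. Define
$$Ef=v+\vartheta\mathcal N\big(1_\Omega(f-\dbar v)\big).$$
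This operator is continuous and pseudolocal. If $\dbar f=0$, then $f=\dbar Gf$ with $Gf$ smooth, so $f_b$ is $\dbar_b$-exact. Hence $f-\dbar v$ has zero tangential part, and $1_\Omega(f-\dbar v)$ is $\dbar$-closed on $\CC^n$. It follows that $\dbar Ef=f$. \epf

\begin{lemma}
We can write $G=A+B$, where $A$ is pseudolocal on $L^2$ and $B$ has an arbitrarily small kernel in $C^\infty(\Omegabar\times\Omegabar)$.
\end{lemma}

\proof We reduce the Neumann problem to the boundary, in the manner of [GS]. Let $\mathcal V$ be the analytic bundle over $M$ of $(0,q)$ covectors with zero normal part. Let $H_0$ be the restriction of $H$ to sections of $\mathcal V$. For smooth $v$, the form $H_0v$ is in the domain of $\dbar^*$.

By Green's formula, $Q(H_0v,H_0w)=(Lv,w)$ for a formally self-adjoint classical pseudodifferential operator $L$ of order $1$. By (\ref{neu}) and the trace theorem for harmonic functions,
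$$(Lv,v)\ge c\|v\|^2_{\epsilon-1/2}.$$
Let $\Lambda$ be an invertible self-adjoint elliptic operator of order $1/2$ on $\mathcal V$. Then $\Lambda L\Lambda$ satisfies (\ref{sub}) with $V=T^*M\setminus0$, and its Friedrichs extension has a bounded self-adjoint inverse $Z'$. By Lemma 4.2 and self-adjointness, $WF(Z')\subset N^*\Delta$. The same is therefore true of $Z=\Lambda Z'\Lambda$, and $ZLv=v$ for smooth $v$.

For smooth $f$ we have $Nf=\Gamma f+H_0v$, where $v=Nf|_M$. Also $Q(Nf,H_0w)=(f,H_0w)$ and $Q(\Gamma f,H_0w)=0$ for all smooth $w$. Hence $Lv=H_0^*f$, and
$$N=\Gamma+H_0ZH_0^* .$$
This identity extends to $L^2$ by continuity. By Lemma 4.1(ii), $Z=Z_0+R$, where $Z_0\in\A$ and $R$ has an arbitrarily small smooth kernel. The operators
\begin{equation}\label{AB}
A=\vartheta\Gamma+\vartheta H_0Z_0H_0^*,\qquad B=\vartheta H_0RH_0^*
\end{equation}
have the required properties, since $H_0:C^\infty(M)\to C^\infty(\Omegabar)$ is continuous. (If $q=n$, then $\mathcal V=0$ and $B=0$.) \epf

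\noindent{\bf Proof of Theorem 1.2.} Put $T=A+E\dbar B$. The kernel of $T-G=(E\dbar-I)B$ is smooth on $\Omegabar\times\Omegabar$, and tends to $0$ with that of $B$.

Let $f\in L^2$ be $\dbar$-closed. The form
$$\dbar Bf=f-\dbar Af$$
is smooth and $\dbar$-closed, and it is analytic wherever $f$ is. By Lemma 6.1, $Tf$ is analytic wherever $f$ is, and $\dbar Tf=\dbar Af+\dbar Bf=f$. \epf

\section{Proof of Corollary 1.3}

\proof For (i) take $\tilde S=I-T_b\dbar_b$, with $q=1$. It fixes the CR functions, $\dbar_b\tilde S=0$, and $\tilde S-S=(G_b-T_b)\dbar_b$.

For (ii) we must extend $I-T\dbar$ to all of $L^2$. Since $H_0$ maps smooth sections into the domain of $\dbar^*$, we have $H_0^*\dbar=(\vartheta H_0)^*$. By (\ref{AB}), $A\dbar$ and $B\dbar$ extend to $L^2$ as
$$A'=\vartheta\Gamma\dbar+\vartheta H_0Z_0(\vartheta H_0)^*,\qquad B'=\vartheta H_0R(\vartheta H_0)^* ,$$
and $A'+B'=I-P$. The kernel of $B'$ is smooth and small.

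Since $\vartheta H_0v$ is harmonic, $\vartheta H_0=HY$ for an operator $Y$ on $M$. This $Y$ is the sum of an analytic differential operator and an analytic matrix times the Dirichlet-to-Neumann operator. The latter is self-adjoint and pseudolocal. So $(\vartheta H_0)^*=Y^*H^*$ is pseudolocal, and hence so are $A'$ and $P+B'=I-A'$.

Define
$$\tilde P=P+(I-E\dbar)B'=(P+B')-E\dbar(P+B').$$
The first expression shows that $\tilde P-P$ has a small smooth kernel. The second shows that $\tilde P$ is pseudolocal. On the domain of $\dbar$ we have $\tilde P=I-T\dbar$, so by continuity $\tilde P$ is a projection onto the nullspace of $\dbar$. \epf

\begin{thebibliography}{Cn2}
\small
\bibitem[BS]{BS} G. Bengel and P. Schapira, D\'ecomposition microlocale analytique des distributions, Ann. Inst. Fourier 29 (1979), 101--124.
\bibitem[Ca]{Ca} D. Catlin, Subelliptic estimates for the $\dbar$-Neumann problem on pseudoconvex domains, Ann. of Math. 126 (1987), 131--191.
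\bibitem[Cn1]{Cn1} S.-C. Chen, Real analytic boundary regularity of the Cauchy kernel on convex domains, Proc. Amer. Math. Soc. 108 (1990), 423--432.
\bibitem[Cn2]{Cn2} Z. Chen, Local real analytic boundary regularity of an integral solution operator of the $\dbar$-equation on convex domains, Pacific J. Math. 156 (1992), 97--105.
\bibitem[Ch]{Ch} M. Christ, The Szeg\H o projection need not preserve global analyticity, Ann. of Math. 143 (1996), 301--330.
\bibitem[CG]{CG} M. Christ and D. Geller, Counterexamples to analytic hypoellipticity for domains of finite type, Ann. of Math. 135 (1992), 551--566.
\bibitem[CL]{CL} M. Christ and S.-Y. Li, On analytic solvability and hypoellipticity for $\dbar$ and $\dbar_b$, arXiv:math/9511204.
\bibitem[DA]{DA} J. P. D'Angelo, {\it Several Complex Variables and the Geometry of Real Hypersurfaces}, CRC Press, 1993.
\bibitem[De]{De} J.-M. Delort, {\it F.B.I. Transformation}, Lecture Notes in Math. 1522, Springer, 1992.
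\bibitem[DF]{DF} K. Diederich and J. E. Forn\ae ss, Pseudoconvex domains with real-analytic boundary, Ann. of Math. 107 (1978), 371--384.
\bibitem[GS]{GS} P. Greiner and E. M. Stein, {\it Estimates for the $\dbar$-Neumann Problem}, Princeton Univ. Press, 1977.
\bibitem[HT]{HT} N. Hanges and F. Treves, Propagation of holomorphic extendability of CR functions, Math. Ann. 263 (1983), 157--177.
\bibitem[He]{He} G. M. Henkin, The Lewy equation and analysis on pseudoconvex manifolds, Russian Math. Surveys 32 (1977), no. 3, 59--130.
\bibitem[H1]{H1} L. H\"ormander, Generators for some rings of analytic functions, Bull. Amer. Math. Soc. 73 (1967), 943--949.
\bibitem[H2]{H2} L. H\"ormander, {\it The Analysis of Linear Partial Differential Operators I, III}, Springer, 1983, 1985.
\bibitem[Kh]{Kh} T. V. Khanh, Equivalence of estimates on a domain and its boundary, arXiv:1704.04349.
\bibitem[K1]{K1} J. J. Kohn, Subellipticity of the $\dbar$-Neumann problem on pseudo-convex domains: sufficient conditions, Acta Math. 142 (1979), 79--122.
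\bibitem[K2]{K2} J. J. Kohn, Estimates for $\dbar_b$ on pseudoconvex CR manifolds, Proc. Sympos. Pure Math. 43 (1985), 207--217.
\bibitem[K3]{K3} J. J. Kohn, The range of the tangential Cauchy--Riemann operator, Duke Math. J. 53 (1986), 525--545.
\bibitem[MN]{MN} C. B. Morrey and L. Nirenberg, On the analyticity of the solutions of linear elliptic systems of partial differential equations, Comm. Pure Appl. Math. 10 (1957), 271--290.
\bibitem[R]{R} R. M. Range, Integral kernels and H\"older estimates for $\dbar$ on pseudoconvex domains of finite type in $\CC^2$, Math. Ann. 288 (1990), 63--74.
\bibitem[Sh]{Sh} Z. Shi, Sobolev and H\"older estimates for the $\dbar$ equation on pseudoconvex domains of finite type in $\CC^2$, arXiv:2410.07655.
\bibitem[Sk]{Sk} H. Skoda, Application des techniques $L^2$ \`a la th\'eorie des id\'eaux d'une alg\`ebre de fonctions holomorphes avec poids, Ann. Sci. \'Ecole Norm. Sup. 5 (1972), 545--579.
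\bibitem[Ta]{Ta} D. S. Tartakoff, The local real analyticity of solutions to $\Box_b$ and the $\dbar$-Neumann problem, Acta Math. 145 (1980), 177--204.
\bibitem[Tr]{Tr} J.-M. Tr\'epreau, Sur la propagation des singularit\'es dans les vari\'et\'es CR, Bull. Soc. Math. France 118 (1990), 403--450.
\bibitem[Tv]{Tv} F. Treves, Analytic hypo-ellipticity of a class of pseudodifferential operators with double characteristics and applications to the $\dbar$-Neumann problem, Comm. Partial Differential Equations 3 (1978), 475--642.
\end{thebibliography}
\end{document}
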